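\documentclass[a4paper,11pt]{amsart}

\usepackage{bbm}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[paper=a4paper,left=20mm,right=20mm,top=25mm,bottom=30mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bmk}{\mathbbm{k}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\modd}{mod}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{Theorem}[proposition]{Theorem}
\newtheorem{Lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{TheoremA}{Theorem}
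\renewcommand{\theTheoremA}{\Alph{TheoremA}}
\theoremstyle{remark}
\newtheorem{Remark}[proposition]{Remark}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label={({\arabic*})}}

\title{Realization of stable constant Jordan types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20C20, 16G20, 14F06}

\begin{document}

\begin{abstract}
Let $E$ be an elementary abelian $p$-group of rank $r\geq 2$ and let $\bmk$ be an algebraically closed field of characteristic $p$. Carlson, Friedlander and Pevtsova asked which Jordan types belong to $\bmk E$-modules of constant Jordan type. In Loewy length two this is a question about the $r$-Kronecker quiver, and the answer is known. We answer it for the stable types of arbitrary modules, up to a factor that depends only on $p$ and $r$: a positive multiple of $[1]^{a_1}\cdots[p-1]^{a_{p-1}}$ occurs if and only if there is no $i\in\{2,\ldots,p-2\}$ with
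\[ a_i\neq 0 \quad\text{and}\quad a_{i-1}=a_{i+1}=0, \]
and then the $p^{4r-3}$-fold multiple occurs. More precisely, for large multiplicities it suffices to add congruences modulo $p^{2(r-1)}$ to this condition. For $r=2$ and $p\geq 7$ the modulus cannot be lowered, because of a new restriction that goes beyond the one predicted by Rickard. For $\ZZ/5\times\ZZ/5$ we determine all stable constant Jordan types.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\bmk$ be an algebraically closed field and $K_r$ be the Kronecker quiver with $r$ arrows. For $r\geq 3$ this quiver is wild, and in place of a classification one asks for the numerical invariants that occur in distinguished classes of representations. Bissinger \cite{Bis24} has solved this problem for the elementary representations. His main step is to find the dimension vectors that are compatible with certain constant rank conditions. The simplest of these requires every non-zero linear combination of the arrows to be injective. It characterizes the representations that define Steiner bundles on $\PP^{r-1}$, and it can be met in dimension $(x,y)$, $x\geq1$, exactly when $y-x\geq r-1$ (see \cite[2.13]{Bis24}).

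Such conditions have their origin in modular representation theory, where Kronecker representations appear as the modules of Loewy length at most two for elementary abelian groups. In that setting elementary representations were used in \cite{Bis19} to find the Jordan types of the indecomposable modules. The present article deals with the realization problem behind these results, without a bound on the Loewy length.

Assume from now on that $\bmk$ has characteristic $p>0$, and let $E$ be an elementary abelian $p$-group of rank $r\geq 2$, so that $\bmk E=\bmk[x_1,\ldots,x_r]/(x_1^p,\ldots,x_r^p)$. Following Carlson, Friedlander and Pevtsova \cite{CFP08}, a finite dimensional $\bmk E$-module has \emph{constant Jordan type} $[1]^{a_1}\cdots[p]^{a_p}$ if every operator $x_t=\sum_i t_ix_i$ with $t\in\bmk^r\setminus\{0\}$ has $a_i$ Jordan blocks of size $i$ on it. Its \emph{stable type} is $\ba=(a_1,\ldots,a_{p-1})$. We denote by
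\[ \cJ_r\subseteq\NN_0^{p-1} \]
the set of all stable types that arise in this way. The problem of deciding which types occur was posed in \cite[Question 9.1]{CFP08}; we refer to \cite{Ben17} for an account of the subject.

For $p\leq 3$ every stable type occurs. For $p\geq5$ attention has centred on restrictions. Benson \cite{Ben10} excluded a single non-projective block of size $2\leq i\leq p-2$, and Baland \cite{Bal11} studied two such blocks. We call $i\in\{2,\ldots,p-2\}$ an \emph{isolated size} of $\ba$ if $a_i\neq0$ and $a_{i-1}=a_{i+1}=0$. Suslin predicted that isolated sizes do not occur (see \cite[Section 9]{CFP08}). Rickard predicted that $a_i=0$ forces the number of blocks of size greater than $i$ to be divisible by $p$, and Benson \cite{Ben14} proved this for $i=1$. Existence is much less explored once a type has gaps. For instance, we know of no example in the literature with stable type $[3]^a[4]^b\neq0$ and $p\geq7$.

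Our main result says that, up to a uniform multiple, every type allowed by Suslin's condition does occur.

\begin{TheoremA}\label{A}
For $\ba\in\NN_0^{p-1}$ the following statements are equivalent.
\begin{enumerate}[(i)]
\item Some positive multiple of $\ba$ lies in $\cJ_r$.
\item $p^{4r-3}\,\ba\in\cJ_r$.
\item $\ba$ has no isolated size.
\end{enumerate}
\end{TheoremA}

Thus the cone spanned by $\cJ_r$ does not depend on $r$, and it imposes no bound on the ratios of the non-zero multiplicities. The existence statement has a sharper form. A \emph{run} of $\ba$ is a maximal interval $I\subseteq\{1,\ldots,p-1\}$ on which all $a_i$ are non-zero. It is \emph{inner} if it contains neither $1$ nor $p-1$. We put $|\ba|_I\coloneqq\sum_{i\in I}a_i$.

\begin{TheoremA}\label{B}
Suppose that $\ba\in\NN_0^{p-1}$ has no isolated size and that each non-zero $a_i$ is at least $p^{4r-3}$. If $p^{2(r-1)}$ divides $|\ba|_I$ for every inner run $I$, then $\ba\in\cJ_r$.
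\end{TheoremA}

We describe the proof and its relation to earlier work. Benson and Pevtsova \cite{BP12} realized the Frobenius pullback of any vector bundle on $\PP^{r-1}$ by a module of stable type $[1]^a$. In Section \ref{S2} we extend the numerical part of their theorem to bundles on which $E$ acts: there is a single module on which $x_t$ has the same stable type as on the fibre over $(t_1^p,\ldots,t_r^p)$. This leaves a lot of room, since each $x_t$ is tested on its own fibre only.

The new idea is to let $x_i$ act on the fibre over $c$ by $x_if$, where $f=\sum_j c_jx_j^p$, after dividing a suitable graded module by $f^e$. On the fibre that matters for $x_t$ we have $f=x_t^p$. So $x_t$ is replaced by $x_t^{p+1}$, which cuts a block of size $pe$ into blocks of the two sizes $e-1$ and $e$. In Section \ref{S3} we use chains of Kronecker representations that attain the bound $y-x=r-1$ to vary the two multiplicities independently.

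The square in the modulus $p^{2(r-1)}$ is not an accident of the construction. In Section \ref{S4} we show that a run which is short compared to the gaps around it satisfies a congruence modulo $p^2$. For a single run in rank two, the necessary and the sufficient conditions then agree.

\begin{TheoremA}\label{C}
Let $2\leq\ell<m\leq p-2$ and $I=\{\ell,\ldots,m\}$. Suppose that $a_i=0$ for $i\notin I$ and $a_i\geq p^6$ for $i\in I$. Then $\ba\in\cJ_2$ if and only if $|\ba|_I$ is divisible by
\[ \begin{cases} p, & \text{if } \min\{\ell,p-m\}\leq|I|,\\ p^2, & \text{if } \min\{\ell,p-m\}>|I|.\end{cases} \]
\end{TheoremA}

In particular, for $p\geq7$ the conditions of Suslin and Rickard are not sufficient, however large the multiplicities are. The stable forms of these two conditions drop out of the argument in Section \ref{S4}. We derive them so that our results can be stated as equivalences; the contribution of this article lies in the existence theorem and in the congruence modulo $p^2$. In the last section we compute $\cJ_2$ completely for $p=5$.

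\section{Preliminaries}\label{S1}

Modules over $\bmk E$ are finite dimensional. We put $n\coloneqq r-1$, $S\coloneqq\bmk[x_1,\ldots,x_r]$ with its standard grading, and $V\coloneqq\bigoplus_i\bmk x_i$. We regard $V$ as a subspace of both $S$ and $\bmk E$.

\subsection{Modules of constant Jordan type}
Direct sums show that $\cJ_r$ is closed under addition. Since $\bmk E$ is free over the subalgebra generated by any $x_t\neq 0$, the Heller shift replaces each non-projective block $[i]$ by $[p-i]$. Hence $\cJ_r$ is also closed under the \emph{reversal} $(a_1,\ldots,a_{p-1})\mapsto(a_{p-1},\ldots,a_1)$.

Let $M$ have constant Jordan type, with block sizes $\lambda_1,\ldots,\lambda_b$. Let $R$ be a commutative $\bmk$-algebra and $\theta\in V\otimes R$. A \emph{frame} for $\theta$ is a family $v_1,\ldots,v_b\in M\otimes R$ such that $\theta^{\lambda_\nu}v_\nu=0$ and the elements $\theta^iv_\nu$ with $0\leq i<\lambda_\nu$ form an $R$-basis.

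\begin{Lemma}\label{frames}
Every point of $V\setminus\{0\}$ has an affine open neighbourhood $U$ such that the tautological element $\theta\in V\otimes\bmk[U]$ has a frame.
\end{Lemma}

\begin{proof}
Each $\theta^i$ has constant rank on the reduced variety $V\setminus\{0\}$. Its kernel is therefore a subbundle of $M\otimes\cO$, whose fibres are the kernels on the fibres. So the vectors of a frame at the given point extend to local sections $v_\nu$ of $\ker\theta^{\lambda_\nu}$. The $\theta^iv_\nu$ form a basis at this point, and hence near it.
\end{proof}

\subsection{Graded modules and Kronecker representations}
Let $W$ be a finite dimensional $\ZZ$-graded $S$-module and $t\neq0$. Then $W$ is a direct sum of graded cyclic $\bmk[x_t]$-modules. A summand that lives in the degrees $s,\ldots,s'-1$ is called a \emph{string} $[s,s')$. It \emph{starts} in degree $s$ and has \emph{length} $s'-s$.

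\begin{Definition}
The module $W$ has \emph{constant graded type} if its list of strings, counted with multiplicities, is the same for all $t\neq0$.
\end{Definition}

This property is preserved by shifts of the grading. It also passes to the truncations $W_{\geq u}/W_{\geq u'}$, whose strings are the intersections of those of $W$ with $[u,u')$.

Two consecutive components of $W$ form a representation of $K_r$. In the next lemma all these representations are relative $1$-projective in the sense of \cite[Section 2.1]{Bis24}. They are modelled on the bundles of Schwarzenberger \cite{Sch61}.

\begin{Lemma}\label{chain}
Let $h_0\geq0$ and $h_1,\ldots,h_m\geq r-1$. There is a module $W(h_0,\ldots,h_m)$ of constant graded type whose strings are $[j,m+1)$ with multiplicity $h_j$, for $0\leq j\leq m$.
\end{Lemma}

\begin{proof}
For $0\leq j\leq m$ let $W_j$ be the space of polynomials in $z$ of degree less than $h_0+\cdots+h_j$. For $j<m$ let $x_i\colon W_j\lra W_{j+1}$ be multiplication by $z^{i-1}$, and let $x_iW_m=0$. These operators commute. For $j<m$ the map $x_t\colon W_j\lra W_{j+1}$ is multiplication by a non-zero polynomial, so it is injective.
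\end{proof}

\begin{corollary}\label{outer}
If $\ba$ has no inner run and each non-zero $a_i$ is at least $r-1$, then $\ba\in\cJ_r$.
\end{corollary}

\begin{proof}
By addition and reversal we may assume that $\ba$ has the single run $\{1,\ldots,m\}$. The module $W(a_m,\ldots,a_1)$ is killed by all $x_i^p$, because $m<p$, and it has the required type.
\end{proof}

Let $B$ be a power of $p$ and let $F\colon S\lra S$ be the homomorphism of $\bmk$-algebras with $F(x_i)=x_i^B$. We denote by $W^{[B]}\coloneqq S\otimes_{F}W$ the base change of $W$ along $F$, graded by $\deg(h\otimes w)=\deg h+B\deg w$.

\begin{Lemma}\label{frob}
If $W$ has constant graded type, then so does $W^{[B]}$. Its strings are
\[ [Bs+|b|,\,Bs'+|b|), \]
where $[s,s')$ runs through the strings of $W$, $b$ runs through $\{0,\ldots,B-1\}^n$, and $|b|=b_1+\cdots+b_n$.
\end{Lemma}

\begin{proof}
Extend $x_t$ to a basis $x_t,y_1,\ldots,y_n$ of $V$. Then $F(S)=\bmk[x_t^B,y_1^B,\ldots,y_n^B]$. Hence $W^{[B]}$ is the direct sum of the spaces $y^bx_t^{i}\otimes W$ with $b$ as above and $0\leq i<B$. We have $x_t^B=F(x_{t'})$ for $t'=(t_1^B,\ldots,t_r^B)$, so
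\[ x_t\cdot(y^bx_t^{B-1}\otimes w)=y^b\otimes x_{t'}w. \]
For fixed $b$, a string of $W$ with respect to $x_{t'}$ thus yields one string with respect to $x_t$, in the stated degrees.
\end{proof}

\section{Geometric considerations and constructions of modules}\label{S2}

Let $\PP\coloneqq\Proj\bmk[c_1,\ldots,c_r]$. For $t\in\bmk^r\setminus\{0\}$ we write $t^{(p)}\coloneqq(t_1^p,\ldots,t_r^p)$. Every closed point of $\PP$ is of this form.

\subsection{From vector bundles to modules}

\begin{Definition}
A \emph{$\bmk E$-bundle} is a vector bundle $\cN$ on $\PP$ together with a homomorphism of algebras $\bmk E\lra\End_{\cO}(\cN)$. Its fibre $\cN|_c$ at a closed point $c$ is a $\bmk E$-module.
\end{Definition}

For bundles with trivial action the next result is contained in \cite{BP12}. The proof combines the correspondence of Bernstein, Gelfand and Gelfand \cite{BGG78} with the passage from $\bmk E$ to a Koszul dg algebra, a technique familiar from \cite{ABIM10}. We use two standard facts. Restriction along a quasi-isomorphism of dg algebras is an equivalence of derived categories \cite{Kel94}. For a finite dimensional self-injective algebra $A$, the stable module category is equivalent to the quotient of $D^b(\modd A)$ by the perfect complexes \cite{Ric89}.

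\begin{Theorem}\label{descent}
For every $\bmk E$-bundle $\cN$ there is a $\bmk E$-module $M$ such that, for all $t\neq0$, the operator $x_t$ has the same non-projective Jordan blocks on $M$ and on $\cN|_{t^{(p)}}$.
\end{Theorem}

\begin{proof}
Tensoring with a line bundle does not change the fibres. By Serre vanishing we may therefore assume that $H^i(\PP,\Omega^j(j)\otimes\cN)=0$ for all $i>0$ and all $j$. The Koszul resolution of the diagonal \cite{Bei78} then yields an exact sequence
\[ 0\lra X_n\otimes\cO(-n)\lra\cdots\lra X_1\otimes\cO(-1)\lra X_0\otimes\cO\lra\cN\lra0 \]
with $X_j=H^0(\PP,\Omega^j(j)\otimes\cN)$. It is natural in $\cN$. Hence the $X_j$ are $\bmk E$-modules, and the differential is $\sum_ic_i\xi_i$ with $\bmk E$-linear maps $\xi_i\colon X_j\lra X_{j-1}$. We let $\xi_i$ vanish on $X_0$. Then $\xi_i^2=0$ and $\xi_i\xi_{i'}=-\xi_{i'}\xi_i$. All terms of the sequence are locally free, so it remains exact on every fibre.

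Let $\Lambda=S\otimes\bigwedge(\xi_1,\ldots,\xi_r)$ be the Koszul dg algebra in which $\xi_i$ has homological degree $1$ and $\partial\xi_i=x_i^p$. We place $X_j$ in degree $-j$ and give $X\coloneqq\bigoplus_jX_j$ the zero differential. Since the $x_i^p$ annihilate $X$, this is a dg $\Lambda$-module. The map $\Lambda\lra\bmk E$ is a quasi-isomorphism, so there is a complex $C$ of $\bmk E$-modules with $C\cong X$ in $D(\Lambda)$. Its total homology is finite dimensional, and we may take $C\in D^b(\modd\bmk E)$. Let $M$ be a $\bmk E$-module which is isomorphic to $C$ modulo perfect complexes.

Fix $t\neq0$, and let $A_t\cong\bmk[x]/(x^p)$ be the subalgebra of $\bmk E$ generated by $x_t$. As $\bmk E$ is free over $A_t$, the objects $M$ and $C$ are isomorphic modulo perfect complexes over $A_t$ as well. The element $\xi_t\coloneqq\sum_it_i^p\xi_i$ satisfies $\partial\xi_t=x_t^p$. Hence
\[ \Lambda_t\coloneqq\bmk[x_t]\oplus\bmk[x_t]\xi_t\subseteq\Lambda \]
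is a dg subalgebra, and $\Lambda\lra\bmk E$ restricts to a quasi-isomorphism $\Lambda_t\lra A_t$. The equivalence $D(A_t)\simeq D(\Lambda_t)$ sends $C$ to $X$, and the perfect complexes to the thick subcategory generated by $\Lambda_t$.

Exactness on the fibre at $t^{(p)}$ says that $(X_\bullet,\xi_t)$ is a resolution of $H\coloneqq\cN|_{t^{(p)}}$. We obtain a surjection $X\lra H$ of dg $\Lambda_t$-modules. Its kernel is filtered by the dg submodules $X_n\oplus\cdots\oplus X_j\oplus\xi_tX_j$ for $1\leq j\leq n$. Up to shift, the subquotients are
\[ (X_j/\xi_tX_{j+1})\oplus\xi_tX_j\;\cong\;\Lambda_t\otimes_{\bmk[x_t]}(X_j/\xi_tX_{j+1}), \]
where $X_{n+1}=0$. A finite dimensional module over the polynomial ring $\bmk[x_t]$ has a finite free resolution, and $\Lambda_t$ is a bounded complex of free $\bmk[x_t]$-modules. So these subquotients lie in the thick subcategory generated by $\Lambda_t$. It follows that $C$ and $H$ are isomorphic modulo perfect complexes over $A_t$. Therefore $M$ and $H$ are stably isomorphic $A_t$-modules.
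\end{proof}

\begin{Remark}
The proof works with any linear resolution of $\cN$ that is compatible with the action. A resolution of length one is a relative $1$-projective representation of $K_r$ with values in $\modd\bmk E$, and $\cN$ is then the associated Steiner bundle.
\end{Remark}

\subsection{Twisting the action}

\begin{proposition}\label{twist}
Let $2\leq e\leq p-1$ and let $W$ be a module of constant graded type whose strings all have length at least $pe$. Let $a$ be the number of strings that start in a degree congruent to one of $1,\ldots,e$ modulo $p+1$, and let $b$ be the number of the remaining strings. Then $[e-1]^a[e]^b\in\cJ_r$.
\end{proposition}

\begin{proof}
Multiplication by $f\coloneqq\sum_ic_ix_i^p$ defines morphisms $W_j\otimes\cO(d)\lra W_{j+p}\otimes\cO(d+1)$. For $d\in\ZZ$ we put
\[ \cN_d\coloneqq\coker\bigl(f^e\colon W_{(p+1)d-pe}\otimes\cO(d-e)\lra W_{(p+1)d}\otimes\cO(d)\bigr), \]
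and we form the finite sum $\cN\coloneqq\bigoplus_d\cN_d$. At the point $t^{(p)}$ the element $f$ becomes $x_t^p$. Since $W$ has constant graded type, the displayed morphism has constant rank, and $\cN$ is a vector bundle.

Multiplication by $x_if$ induces morphisms $\cN_d\lra\cN_{d+1}$. The resulting $r$ endomorphisms of $\cN$ commute, and their $p$-th powers vanish because $e\leq p$. We make $\cN$ a $\bmk E$-bundle by letting the generator $x_i$ act as $x_if$. Then
\[ \cN|_{t^{(p)}}=\bigoplus_{d\in\ZZ}\,(W/x_t^{pe}W)_{(p+1)d}, \]
and the element $x_t\in\bmk E$ acts on this space as multiplication by $x_t^{p+1}\in S$.

A string of $W$ starting in degree $s$ gives the string $[s,s+pe)$ of $W/x_t^{pe}W$. It contributes exactly one Jordan block to the fibre, whose size is the number of multiples of $p+1$ in $[s,s+pe)$. The interval $[s-e,s+pe)$ contains exactly $e$ such multiples. So the size is $e-1$ if $[s-e,s)$ contains a multiple of $p+1$, and it is $e$ otherwise. The first case occurs precisely for $s\equiv1,\ldots,e$ modulo $p+1$. Now Theorem \ref{descent} provides the module.
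\end{proof}

\section{Existence of modules}\label{S3}

In this section we write $Q\coloneqq p^{2n}=p^{2(r-1)}$.

\subsection{Two consecutive sizes}
We fix $2\leq e\leq p-1$ and abbreviate $[e-1]^a[e]^b$ by $(a,b)$. Since $pe<p^2$, Proposition \ref{twist} applies to every module of constant graded type whose strings have length at least $p^2$.

\begin{Lemma}\label{basic}
Let $h\coloneqq\frac{Q-1}{p+1}$. Then $(eh,\,Q-eh)$ and $(eh+1,\,Q-eh-1)$ lie in $\cJ_r$.
\end{Lemma}

\begin{proof}
By Lemma \ref{frob} the module $W=\bmk^{[p^2]}=S/(x_1^{p^2},\ldots,x_r^{p^2})$ has $Q$ strings, all of length $p^2$. Their starting degrees have the generating function $(1+z+\cdots+z^{p^2-1})^n$. We compute modulo $z^{p+1}-1$ and put $\sigma\coloneqq1+z+\cdots+z^p$. Since $p^2=(p-1)(p+1)+1$, we have
\[ 1+z+\cdots+z^{p^2-1}\equiv1+(p-1)\sigma\quad\text{and}\quad\sigma^2\equiv(p+1)\sigma. \]
The generating function is therefore congruent to $1+h'\sigma$ for an integer $h'$, and evaluation at $z=1$ gives $h'=h$. So $h+1$ strings start in the residue class $0$, and $h$ strings start in each of the other classes. We apply Proposition \ref{twist} to $W$, and to $W$ with all degrees raised by one.
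\end{proof}

\begin{example}
Let $p=7$, $r=2$ and $e=4$. Then $Q=49$ and $h=6$. Hence $\ZZ/7\times\ZZ/7$ has modules of stable constant Jordan types $[3]^{24}[4]^{25}$ and $[3]^{25}[4]^{24}$.
\end{example}

Sums of these types have almost fixed proportions. To change one multiplicity alone, we need arbitrarily many strings that start in the same degree, accompanied by a bounded number of others. This is possible because the bound $r-1$ in Lemma \ref{chain} does not depend on $h_0$.

\begin{Lemma}\label{long}
There are $u,u',v,v'\in\NN_0$ with $u+u'=v+v'=n^2Q$ such that
\[ (u+dQ,\,u')\in\cJ_r\quad\text{and}\quad(v,\,v'+dQ)\in\cJ_r\qquad\text{for all }d\in\NN_0. \]
\end{Lemma}

\begin{proof}
Consider $W(d,n,\ldots,n)$, where the entry $n$ appears $n$ times. Its strings are $[0,n+1)$ with multiplicity $d$ and $[j,n+1)$ with multiplicity $n$ for $1\leq j\leq n$. We put $B\coloneqq p^2$ and
\[ W\coloneqq\bigl(W(d,n,\ldots,n)^{[B]}\bigr)_{\geq nB}. \]
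By Lemma \ref{frob} this module has constant graded type, with strings
\[ \bigl[\max\{jB+|b|,\,nB\},\;(n+1)B+|b|\bigr),\qquad 0\leq j\leq n,\quad b\in\{0,\ldots,B-1\}^n. \]
Each of them has length at least $B$. Since $|b|<nB$, the $dQ$ strings with $j=0$ all start in degree $nB$. The other $n^2Q$ strings do not depend on $d$. We shift the grading so that the degree $nB$ becomes $1$, respectively $0$, and apply Proposition \ref{twist}.
\end{proof}

\begin{proposition}\label{pairs}
If $a,b\geq2Q^2$ and $Q$ divides $a+b$, then $(a,b)\in\cJ_r$.
\end{proposition}

\begin{proof}
Choose $0\leq j<Q$ with $j\equiv a-u-v$ modulo $Q$. We add $Q-j$ copies of the first type in Lemma \ref{basic}, $j$ copies of the second, and one type from each family in Lemma \ref{long}. This shows that $(\alpha+dQ,\,\beta+d'Q)\in\cJ_r$ for all $d,d'\in\NN_0$, where
\[ \alpha\coloneqq u+v+Qeh+j,\qquad\beta\coloneqq u'+v'+Q^2-Qeh-j. \]
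These numbers are non-negative, and $\alpha+\beta=2n^2Q+Q^2\leq2Q^2$. Hence $\alpha\leq a$ and $\beta\leq b$. We have $\alpha\equiv a$ modulo $Q$ by the choice of $j$. Since $Q$ divides $\alpha+\beta$ and $a+b$, we also have $\beta\equiv b$.
\end{proof}

\subsection{Arbitrary types}

\begin{proof}[Proof of Theorem \ref{B}]
Since $\cJ_r$ is closed under addition, we may assume that $\ba$ has a single run $I=\{\ell,\ldots,m\}$. If $I$ is not inner, Corollary \ref{outer} applies. So let $I$ be inner. Then $p\geq5$ and $\ell<m$, and $a_i\geq pQ^2\geq5Q^2$ for all $i\in I$.

We split each multiplicity as $a_i=a_i'+a_i''$. Put $a_\ell'\coloneqq0$ and $a_m''\coloneqq0$. For $i=\ell+1,\ldots,m-1$ in turn, choose $a_i'$ such that
\[ 2Q^2\leq a_i'<2Q^2+Q\quad\text{and}\quad Q\mid a_{i-1}''+a_i'. \]
Then $a_i''\geq2Q^2$ for $\ell\leq i<m$. As $Q$ divides $|\ba|_I$, it also divides $a_{m-1}''+a_m'$. Thus $\ba$ is the sum of the types $[e-1]^{a_{e-1}''}[e]^{a_e'}$ with $\ell<e\leq m$, and each of them lies in $\cJ_r$ by Proposition \ref{pairs}.
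\end{proof}

\section{Restrictions on multiplicities}\label{S4}

We fix a module $M$ of constant Jordan type with stable type $\ba$, and an interval $I=\{\ell,\ldots,m\}$ with $2\leq\ell\leq m\leq p-2$ and $N\coloneqq|\ba|_I>0$. Let $g$ be the distance between $I$ and the set
\[ \{0,p\}\cup\{j\notin I\mid a_j\neq0\}. \]
We assume that $g\geq2$. This holds for every inner run.

\subsection{Matrices attached to an interval}
Let $R$ be $\bmk$ or $\bmk[[s]]$, and suppose that $\theta\in V\otimes R$ has a frame. We let a variable $T$ act on $M\otimes R$ as $\theta$. The frame gives a presentation
\[ M\otimes R=\hat L/\hat L',\qquad\hat L=\bigoplus_{j=1}^pL_j,\qquad\hat L'=\bigoplus_{j=1}^pT^jL_j, \]
where $L_j$ is a free $R[[T]]$-module with one basis vector for each block of size $j$. We put
\[ L\coloneqq\bigoplus_{j\in I}L_j,\qquad L'\coloneqq\bigoplus_{j\in I}T^jL_j,\qquad\Gamma\coloneqq\{Z\in\End_{R[[T]]}(L)\mid ZL'\subseteq L'\}. \]
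So $\Gamma$ is an algebra of $N\times N$ matrices, which does not depend on $\theta$ or on the frame. We have $T^mL\subseteq L'\subseteq T^\ell L$. For an $R[[T]]$-linear endomorphism $Z$ of $L$ this implies
\begin{equation}\label{est}
ZL\subseteq T^{-j}L'\;\Longrightarrow\;Z\in T^{\ell-j}\Gamma,\qquad\quad ZL'\subseteq T^jL\;\Longrightarrow\;Z\in T^{j-m}\Gamma.
\end{equation}
Given an additive operator $X$ on $\hat L$ and $j\notin I$, we denote its components $L\lra L$, $L_j\lra L$ and $L\lra L_j$ by $X_{II}$, $X_{Ij}$ and $X_{jI}$.

\begin{Definition}
Let $\theta\in V\setminus\{0\}$ and $y\in V$. Choose a frame for $\theta$ over $\bmk$ and a $\bmk[[T]]$-linear lift $\hat Y$ of $y$ to $\hat L$. We call $Y\coloneqq\hat Y_{II}\in\Gamma$ a \emph{matrix of $y$ at $\theta$}.
\end{Definition}

\begin{Lemma}\label{choices}
Let $Y$ be a matrix of $y$ at $\theta$. Then $Y$ is nilpotent modulo $T$, and every other matrix of $y$ at $\theta$ is conjugate to an element of $Y+T^g\Gamma$.
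\end{Lemma}

\begin{proof}
Fix the frame. Let $X,X'$ be lifts of endomorphisms of the $\bmk[\theta]$-module $M$, and let $j\notin I$ with $L_j\neq0$. The map $X_{Ij}X'_{jI}$ sends $L$ into $T^{-j}L'$ and $L'$ into $T^jL$. Since $j\leq\ell-g$ or $j\geq m+g$, it lies in $T^g\Gamma$ by \eqref{est}. If $X$ lifts the zero map, then $X_{II}L\subseteq L'$, so $X_{II}\in T^\ell\Gamma\subseteq T^g\Gamma$. Hence $X\mapsto X_{II}$ induces a homomorphism of algebras
\[ \End_{\bmk[\theta]}(M)\lra\Gamma/T^g\Gamma. \]
As $y$ is nilpotent, the first claim follows. A change of frame amounts to conjugating $y$ by an automorphism of the $\bmk[\theta]$-module $M$. Units of $\Gamma/T^g\Gamma$ lift to units of $\Gamma$, because $T\Gamma$ is contained in the radical. This gives the second claim.
\end{proof}

\subsection{Bounding denominators}
A priori the $i$-th power of $Y/T$ has a pole of order up to $i$. Constant Jordan type forces a much smaller order.

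\begin{Lemma}\label{growth}
Let $\theta\in V\setminus\{0\}$ and $y\in V$. There is a matrix $Y$ of $y$ at $\theta$ such that $\varphi\coloneqq Y/T$ satisfies
\[ \varphi^iT^{-\ell}L'\subseteq L\quad\text{and}\quad\varphi^{i'}T^mL\subseteq L' \]
for $0\leq i,i'\leq2$. If $g>|I|$, these inclusions hold for $0\leq i\leq p-\ell$ and $0\leq i'\leq m$.
\end{Lemma}

\begin{proof}
By Lemma \ref{frames} the element $\theta+sy$ has a frame $(v_\nu)$ over $R=\bmk[[s]]$. Let $\hat Y$ be an $R[[T]]$-linear lift of $y$ to $\hat L$, and put $Y\coloneqq\hat Y_{II}$. We prove the inclusions over $R$. They express the divisibility of certain matrix entries by powers of $T$, so they persist when we set $s=0$.

\emph{Step 1: A differential operator.} The operator $\frac{d}{ds}$ on $M\otimes R$ commutes with $y$. Since $T$ acts as $\theta+sy$, we have
\[ \tfrac{d}{ds}(hv)=(\partial_sh)v+(\partial_Th)yv+h\tfrac{d}{ds}v\qquad\text{for }h\in R[[T]],\ v\in M\otimes R. \]
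Hence $\frac{d}{ds}$ lifts to the operator $\hat D\coloneqq\partial_s+\hat Y\partial_T+A$ on $\hat L$. Here the partial derivatives act on coordinates, and the linear map $A$ sends the $\nu$-th basis vector to a lift of $\frac{d}{ds}v_\nu$. In particular, $\hat D$ preserves $\hat L'$, and $[\hat D,\hat Y]$ maps $\hat L$ into $\hat L'$. The component $D\coloneqq\hat D_{II}$ preserves $L$ and $L'$. It extends to $L[T^{-1}]$, and
\begin{equation}\label{leib}
D(T^cv)=c\,\varphi T^cv+T^cDv\qquad\text{for }c\in\ZZ.
\end{equation}

\emph{Step 2: We have $[D,Y]\in T^{g-1}\Gamma$.} Write
\[ [D,Y]=[\hat D,\hat Y]_{II}-\sum_{j\notin I}Z_j,\qquad Z_j\coloneqq\hat D_{Ij}\hat Y_{jI}-\hat Y_{Ij}\hat D_{jI}. \]
In each term the derivatives of the argument cancel, so all terms are $R[[T]]$-linear. The first maps $L$ into $L'$ and thus lies in $T^\ell\Gamma$. Let $j\notin I$ with $L_j\neq0$. For $v\in L_j$ we have
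\[ \hat D_{Ij}(T^jv)=jT^{j-1}\hat Y_{Ij}v+T^j\hat D_{Ij}v. \]
The left hand side lies in $L'$, and $\hat Y_{Ij}L_j\subseteq T^{-j}L'$. Therefore $\hat D_{Ij}L_j\subseteq T^{-j-1}L'$, which gives $Z_jL\subseteq T^{-j-1}L'$. The same formula shows $\hat D_{Ij}(T^jL_j)\subseteq T^{j-1}L$. Since $\hat Y_{jI}$ and $\hat D_{jI}$ map $L'$ into $T^jL_j$, we also get $Z_jL'\subseteq T^{j-1}L$. Now $j\leq\ell-g$ or $j\geq m+g$, and \eqref{est} yields $Z_j\in T^{g-1}\Gamma$.

Together with \eqref{leib} this shows
\begin{equation}\label{ricc}
[D,\varphi]=-\varphi^2+\delta\qquad\text{with }\delta\in T^{g-2}\Gamma.
\end{equation}

\emph{Step 3: Induction.} Let $(K,K',c)$ be one of the triples $(L',L,-\ell)$ and $(L,L',m)$, and put $K_i\coloneqq\sum_{j=0}^i\varphi^jT^cK$. Then $K_0\subseteq K'$ and $\delta K_0\subseteq K_0$. If $g>|I|$, we even have $\delta K'\subseteq T^{m-\ell}K'\subseteq K_0$. Consider the statement
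\[ (P_i)\qquad K_i\subseteq K',\quad\text{and}\quad D\varphi^iv\equiv(c-i)\varphi^{i+1}v\pmod{K_i}\quad\text{for all }v\in K_0. \]
By \eqref{leib}, $(P_0)$ holds. Assume that $(P_i)$ holds and that $p\nmid c-i$. Since $D$ preserves $K'$, the congruence gives $K_{i+1}\subseteq K'$. By \eqref{ricc} we have
\[ D\varphi^{i+1}v=\varphi D\varphi^iv-\varphi^{i+2}v+\delta\varphi^iv. \]
So $(P_{i+1})$ holds as soon as $\delta K_i\subseteq K_0$. This is the case if $i=0$, and also if $g>|I|$.

The condition $p\nmid c-i$ is satisfied for $0\leq i<p-\ell$ by the first triple, and for $0\leq i<m$ by the second. Since $p-\ell\geq2$ and $m\geq2$, all assertions follow.
\end{proof}

\subsection{Characteristic polynomials}
For a square matrix $Y$ we define $\chi_j(Y)$ by $\det(1+\varepsilon Y)=\sum_j\chi_j(Y)\varepsilon^j$.

\begin{Lemma}\label{det}
Let $\kappa\geq1$. Suppose that for all $\theta\in V\setminus\{0\}$ and $y\in V$ there are a matrix $Y$ of $y$ at $\theta$ and a lattice $K\in\{L,L'\}$ with
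\[ T^{g-2}(Y/T)^iK\subseteq K\qquad\text{for }0\leq i<\kappa. \]
Then $p$ divides $\binom Nj$ for $1\leq j\leq\kappa$.
\end{Lemma}

\begin{proof}
We show by induction on $j\in\{1,\ldots,\kappa\}$ that $\chi_j(Y)\in T^{j+1}\bmk[[T]]$ for all $\theta$, all $y$ and all matrices $Y$ of $y$ at $\theta$. The lemma follows by taking $y=\theta$ and $Y=T\cdot1$, for which $\chi_j(Y)=\binom NjT^j$.

We first check that $\chi_j(Y)$ modulo $T^{j+1}$ depends only on $\theta$ and $y$. Let $Y$ and $K$ be as in the hypothesis and put $\varphi\coloneqq Y/T$. By Lemma \ref{choices} any other matrix is conjugate to $T(\varphi+\eta)$ with $\eta\in T^{g-1}\Gamma$. Modulo $\varepsilon^{j+1}$ we have
\[ \det\bigl(1+\varepsilon(\varphi+\eta)\bigr)=\det(1+\varepsilon\varphi)\cdot\det\Bigl(1+\sum_{i=0}^{j-1}(-1)^i\varepsilon^{i+1}\varphi^i\eta\Bigr). \]
Each $\varphi^i\eta$ in this sum maps $K$ into $TK$. So the second factor lies in $1+\varepsilon T\,\bmk[[T]][\varepsilon]$. By induction, the coefficients of $\varepsilon^0,\ldots,\varepsilon^{j-1}$ in the first factor lie in $\bmk[[T]]$. Hence $\chi_j(\varphi+\eta)-\chi_j(\varphi)\in T\bmk[[T]]$, as required.

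For fixed $y$ and $0\leq d\leq j$, the coefficient of $T^d$ in $\chi_j(Y)$ is therefore a well-defined function $\psi_d$ of $\theta\in V\setminus\{0\}$. It is regular, because on an open set $U$ as in Lemma \ref{frames} we may take $Y$ with entries in $\bmk[U][T]$. For $\alpha\in\bmk^\times$, a frame for $\theta$ is also a frame for $\alpha\theta$, and $Y(\alpha^{-1}T)$ is a matrix of $y$ at $\alpha\theta$. Thus
\[ \psi_d(\alpha\theta)=\alpha^{-d}\psi_d(\theta). \]
Since $\dim V\geq2$, every regular function on $V\setminus\{0\}$ is a polynomial. This forces $\psi_d=0$ for $d\geq1$. Finally $\psi_0=0$, because $Y$ is nilpotent modulo $T$.
\end{proof}

\begin{Theorem}\label{restr}
With the notation and assumptions of this section, the following statements hold.
\begin{enumerate}
\item $p$ divides $N$.
\item $\ell<m$.
\item If $g>|I|$, then $p^2$ divides $N$.
\item If $m=\ell+1$, then $a_\ell\neq1$ and $a_m\neq1$.
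\end{enumerate}
\end{Theorem}

\begin{proof}
For each pair $(\theta,y)$ we take $Y$ and $\varphi$ as in Lemma \ref{growth}.
\begin{enumerate}
\item The hypothesis of Lemma \ref{det} holds for $\kappa=1$, since $g\geq2$.

\item If $\ell=m$, then $L'=T^\ell L$ and Lemma \ref{growth} gives $\varphi L\subseteq L$. So Lemma \ref{det} applies with $\kappa=N$. This is absurd, as $\binom NN=1$.

\item Composing the two inclusions of Lemma \ref{growth}, we obtain $T^{m-\ell}\varphi^iL\subseteq L$ for $0\leq i\leq p-\ell+m$. Since $g-2\geq m-\ell$, Lemma \ref{det} applies with $\kappa=p$. Hence $p$ divides $N$ and $\binom Np$. By Lucas' theorem, $\binom Np\equiv N/p$ modulo $p$.

\item We write $Y$ in block form with respect to $L=L_\ell\oplus L_m$, and we note that $T^{-\ell}L'=L_\ell\oplus TL_m$. The block $Y_{m\ell}\colon L_\ell\lra L_m$ is divisible by $T$, because $Y\in\Gamma$. Lemma \ref{growth} with $i=i'=1$ shows that $Y_{\ell\ell}$ and $Y_{mm}$ are divisible by $T$. With $i=i'=2$ it shows that both diagonal blocks of $Y^2$ are divisible by $T^2$. Let $G$ and $H$ be the reductions of $Y_{\ell m}$ and $Y_{m\ell}/T$ modulo $T$. Then $GH=0$ and $HG=0$.

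Assume that $a_\ell=1$ or $a_m=1$. One of the two products is then a column times a row, so $G=0$ or $H=0$. In the first case $\varphi L\subseteq L$, and in the second case $\varphi L'\subseteq L'$. Again Lemma \ref{det} applies with $\kappa=N$, a contradiction. \qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
(iii) $\implies$ (ii). The type $p^{4r-3}\ba$ satisfies the hypotheses of Theorem \ref{B}.

(ii) $\implies$ (i). There is nothing to prove.

(i) $\implies$ (iii). An isolated size of $\ba$ is an inner run with one element of every positive multiple of $\ba$. This is excluded by Theorem \ref{restr}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Here $g=\min\{\ell,p-m\}$, so the divisibility is necessary by Theorem \ref{restr}(1) and (3). If $p^2$ divides $|\ba|_I$, then $\ba\in\cJ_2$ by Theorem \ref{B}.

It remains to treat the case where $g\leq|I|$ and $p$ divides $|\ba|_I$. After a reversal we may assume that $\ell\leq|I|$, that is, $2\ell-1\leq m$. By Lemma \ref{frob} the module $\bmk E=\bmk^{[p]}$ has the strings $[j,j+p)$ with $0\leq j<p$. Each of them meets $[p-\ell,p+\ell-1)$ in at least $\ell$ and at most $2\ell-1$ degrees. Hence the truncation $(\bmk E)_{\geq p-\ell}/(\bmk E)_{\geq p+\ell-1}$ has a constant Jordan type $\mathbf b$ with exactly $p$ blocks, whose sizes all lie in $I$. Choose $0\leq d<p$ such that $p^2$ divides $|\ba|_I-dp$. The entries of $\ba-d\,\mathbf b$ on $I$ are at least $p^6-p^2\geq p^5$. So Theorem \ref{B} gives $\ba-d\,\mathbf b\in\cJ_2$, and therefore $\ba\in\cJ_2$.
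\end{proof}

\section{Examples}\label{S5}

Let $r=2$. For $p=7$ and $a,b\geq7^6$, Theorem \ref{C} gives
\[ [2]^a[3]^b\in\cJ_2\iff7\mid a+b,\qquad\quad[3]^a[4]^b\in\cJ_2\iff49\mid a+b. \]
For $p=5$, the smallest prime for which there are restrictions, one more family of modules allows us to remove all assumptions on the multiplicities.

\begin{Lemma}\label{small}
Let $p\geq5$, $d\geq1$ and $2\leq w\leq d+1$. Then $[2]^w[3]^{dp-w}\in\cJ_2$.
\end{Lemma}

\begin{proof}
The $p$-th powers in $S_{dp}$ form a subspace of dimension $d+1$. Let $U$ be a $w$-dimensional subspace of it containing $x_1^{dp}$ and $x_2^{dp}$, and consider the module
\[ M\coloneqq S_{dp-2}\oplus S_{dp-1}\oplus(S_{dp}/U) \]
of dimension $3dp-w$. For $t\neq0$ the elements of $U$ divisible by $x_t$ form a hyperplane in $U$. Being $p$-th powers, they are divisible by $x_t^2$. So $x_t$ has rank $2dp-w$ on $M$, and $x_t^2$ has rank $dp-w$. Together with $x_t^3M=0$, this determines the Jordan type.
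\end{proof}

\begin{Theorem}\label{five}
Let $p=5$. A type $\ba=(a_1,a_2,a_3,a_4)$ lies in $\cJ_2$ if and only if one of the following conditions holds.
\begin{enumerate}[(i)]
\item $\ba$ has no inner run.
\item $a_1=a_4=0$, $a_2\geq2$, $a_3\geq2$, and $5$ divides $a_2+a_3$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $\ba\in\cJ_2$ have an inner run. By Theorem \ref{restr}(2) this run is $\{2,3\}$, and parts (1) and (4) of the same theorem give (ii).

Types as in (i) lie in $\cJ_2$ by Corollary \ref{outer}. For types as in (ii) we write $a_2+a_3=5d$ and use induction on $d$. After a reversal we may assume that $a_2\leq a_3$. If $a_2=2$, then Lemma \ref{small} applies. If $a_2=3$, then $d\geq2$ and it applies again. If $a_2\geq4$, then $a_3\geq5$, and $\ba$ is the sum of $[2]^2[3]^3$ and a smaller type satisfying (ii).
\end{proof}

\begin{Remark}
We have not determined $\cJ_r$ itself in general. For large multiplicities, the remaining question is which congruences between those of Theorem \ref{restr} and those of Theorem \ref{B} are necessary when there are several runs or when $r\geq3$. The bound $p^{4r-3}$ has not been optimized, and our construction does not prescribe the number of blocks of size $p$.
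\end{Remark}

\end{document}
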